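\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Decision trees and topology of arrangements]
{Linear decision trees and topology of subspace arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $2^\tau$ be the value at $2$ of the Poincar\'e polynomial of the complement
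of a real subspace arrangement. By the method of Bj\"orner and Lov\'asz, a linear
decision tree for membership in the arrangement has depth at least $\tau/2$.
We prove a converse: depth $O(\tau^2\log^2 2\tau)$ always suffices, whatever the
ambient dimension. The exponent $2$ is best possible. We also characterize the
depth of every semilinear set up to a polynomial, and we give applications to the
diagonal arrangements of shellable complexes and matroids.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An \emph{arrangement} $\A$ in $\R^n$ is a finite nonempty set of nonempty proper
affine subspaces, none of which contains another. It is \emph{diagonal} if each
member is given by equations $x_{i_1}=\dots=x_{i_r}$. Its \emph{complement} is
$$
\M_\A=\R^n-\bigcup_{V\in\A}V .
$$

A \emph{linear decision tree} examines an unknown point $x\in\R^n$ by a sequence
of \emph{tests}. A test returns the sign ($+$, $0$ or $-$) at $x$ of an affine
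function, chosen deterministically from the earlier answers. For
$\Sigma\subseteq\R^n$, let $C(\Sigma)$ be the least depth of a tree that decides
whether $x\in\Sigma$, and put $C(\A)=C(\M_\A)$.

Bj\"orner, Lov\'asz and Yao \cite{BLY} bounded $C(\A)$ from below using the
M\"obius function, and Bj\"orner and Lov\'asz \cite{BL} did so using the Betti
numbers of $\M_\A$. For the problem of finding $k$ equal numbers among $n$, the
bound has the right order. This application was one of the main reasons for the
study of diagonal arrangements by Bj\"orner and Welker \cite{BW}, Kozlov
\cite{Ko} and Kim \cite{Kim}. It leaves open how much the method can miss. Can an
arrangement be hard to decide although its complement has little homology?

We answer this for all arrangements. Fix a field $\FF$ of coefficients, take
logarithms to base $2$, and define
$$
\tau(\A)=\log\sum_{i\ge0}2^i\dim H^i(\M_\A;\FF).
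$$
Within a constant factor, $\tau$ is the logarithm of the total Betti number plus
the highest degree in which cohomology occurs. All implied constants below are
absolute.

\begin{theorem}\label{main}
For every arrangement $\A$, with $\tau=\tau(\A)$,
$$
\tau/2\le C(\A)\le O(\tau^2\log^2 2\tau).
$$
\end{theorem}

The first inequality is a graded form of the theorem in \cite{BL}, and our
contribution is the second. It shows that the Poincar\'e polynomial alone
determines the complexity up to a square and logarithmic factors. The square
cannot be avoided, even if one knows the homotopy type of the complement and the
intersection poset.

\begin{theorem}\label{sharp}
For each $r\ge3$ there are arrangements $\A$ and $\A'$ in $\R^{r(r+1)/2}$, each
consisting of the same number $m=2^{O(r)}$ of pairwise disjoint subspaces of
codimension $r$, such that
$$
C(\A)\ge r(r+1)/2\qquad\text{and}\qquad C(\A')=O(r).
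$$
Both complements are homotopy equivalent to a wedge of $m$ spheres of dimension
$r-1$, so $\tau(\A)=\tau(\A')=\Theta(r)$.
\end{theorem}

For general semilinear sets, Betti numbers cannot give an upper bound, as a convex
polygon with many sides shows. There is nevertheless a characterization up to a
polynomial. The \emph{step function} $[\ell>0]$ of an affine function $\ell$ is
the indicator function of the set where $\ell$ is positive. Let $\lambda(\Sigma)$
be the least value of $\delta+\log N$ such that the indicator function of $\Sigma$
is a real polynomial of degree at most $\delta$ in $N$ step functions.

\begin{theorem}\label{general}
For every semilinear set $\Sigma$ other than $\emptyset$ and $\R^n$,
$$
\lambda(\Sigma)/3\le C(\Sigma)\le O(\lambda(\Sigma)^{14}).
$$
\end{theorem}

This is an analogue, for the degree filtration of Varchenko and Gelfand \cite{VG},
of the theorem of Nisan and Szegedy \cite{NS} relating the degree of a Boolean
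function to its decision tree depth. We have not tried to optimize the exponent
$14$.

The next example shows that the dimension can be exponentially larger than $\tau$,
even when every coordinate matters. Thus Theorem~\ref{main} does not follow from
bounds that are polynomial in $n$.

\begin{example}
In $\R^{m+1}$, take the subspaces $\{x_0=j,\ x_j=0\}$ for $j=1,\dots,m$. They are
pairwise disjoint of codimension $2$, so $\tau=\log(2m+1)$. A binary search for
$x_0$, followed by one more test, decides membership.
\end{example}

Section~\ref{sec-basic} fixes notation and Section~\ref{sec-known} discusses
earlier bounds. Theorems~\ref{main}, \ref{sharp} and \ref{general} are proved in
Sections~\ref{sec-main}, \ref{sec-sharp} and \ref{sec-general}. In
Section~\ref{sec-examples} we return to diagonal arrangements.

\section{Basic notions and definitions}\label{sec-basic}

The \emph{cell} of a node of a tree is the set of inputs that reach it. It is
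convex and open in its affine hull. A statement is \emph{known} at a node if it
holds throughout the cell. We use the standard fact, proved by induction on $N$,
that $N$ affine functions on $\R^d$ take at most $(2N+1)^d$ sign vectors. The
\emph{normal space} of an affine subspace $X\subseteq W$ consists of the linear
parts of the affine functions on $W$ that vanish on $X$.

The \emph{intersection poset} $L_\A$ is the set of nonempty intersections of
members of $\A$, ordered by reverse inclusion, with $\hat0=\R^n$. We need a model
for the homology of its intervals that behaves well under restriction.

\begin{definition}
For an affine subspace $W$ and $J\subseteq\A$, put $W_J=W\cap\bigcap_{V\in J}V$.
For a nonempty affine subspace $X\subseteq W$, let $T_W(X)$ be the chain complex
over $\FF$ with basis $\{J: W_J=X\}$, where $J$ has degree $|J|$. Its differential
is the simplicial boundary with all terms outside this basis deleted. We call $X$
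\emph{essential in $W$} if $T_W(X)$ has nonzero homology.
\end{definition}

If $W$ lies in no member of $\A$, then $W$ is essential in itself, and we let
$u(W)$ be the largest codimension in $W$ of an essential subspace. We write $T(X)$
and $u$ when $W=\R^n$.

For $X>\hat0$, the crosscut theorem \cite[Theorem 10.8]{Bj} gives
$H_p(T(X))\cong\widetilde H_{p-2}(\hat0,X)$. The formula of Goresky and
MacPherson therefore reads as follows. It also holds over $\mathbb Z$.

\begin{theorem}[\cite{GM}]\label{GM}
$H^i(\M_\A)\cong\bigoplus_{X\in L_\A}H_{\codim X-i}(T(X))$.
\end{theorem}

Each $V\in\A$ contributes a class of degree $\codim V-1$. Hence $\tau\ge1$ and
\begin{equation}\label{weight}
\sum_{V\in\A}2^{\codim V}\le 2^{\tau+1}.
\end{equation}

We will use two results on a monomial ideal $I$ in a polynomial ring $R$ over
$\FF$. Its \emph{lcm-lattice} consists of the least common multiples of sets of
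minimal generators, ordered by divisibility.

\begin{theorem}\label{monomial}
\begin{enumerate}
\item \textup{(Gasharov, Peeva and Welker \cite{GPW})} For $j\ge1$, the Betti
number $\beta_j(R/I)$ is the sum of $\dim\widetilde H_{j-2}(\hat0,Y)$ over all
$Y>\hat0$ in the lcm-lattice.
\item \textup{(Brun and R\"omer \cite{BR})} If $\beta_p(R/I)\ne0$, then
$\beta_j(R/I)\ge\binom pj$ for $0\le j\le p$.
\end{enumerate}
\end{theorem}

\section{Bounds that were known}\label{sec-known}

The lower bound in Theorem~\ref{main} comes from the argument of \cite{BL} by
keeping track of degrees.

\begin{proposition}\label{lower}
$C(\A)\ge\tau(\A)/2$.
\end{proposition}

\begin{proof}
For a cell $K$ put $P(K)=\sum_i2^i\dim H^i(K\cap\M_\A)$. At a leaf,
$K\cap\M_\A$ is convex or empty, so $P(K)\le1$. A test whose sign is not constant
on $K$ divides it into $K_+$, $K_-$ and a hyperplane section $K_0$. The Gysin
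sequence
$$
H^{i-1}(K_0\cap\M_\A)\to H^i(K\cap\M_\A)\to H^i((K_+\cup K_-)\cap\M_\A)
$$
gives $P(K)\le P(K_+)+P(K_-)+2P(K_0)$. Hence $P(\R^n)\le4^{C(\A)}$.
\end{proof}

Earlier general upper bounds concern \emph{point location}, which asks for the
signs of $N$ given affine functions on $\R^d$. Trees of depth $d^{O(1)}\log N$ were
given by Meiser \cite{Me}, Ezra and Sharir \cite{ES}, and Kane, Lovett and Moran
\cite{KLM}. Hopkins, Kane, Lovett and Mahajan \cite{HKLM} reached a nearly linear
dependence on $d$ with randomized trees. For an arrangement of hyperplanes,
$2^\tau$ is the number of regions, so the rank and $\log|\A|$ are both at most
$\tau$. In that special case these results already give $C(\A)\le(2\tau)^{O(1)}$.

\section{Proof of the main theorem}\label{sec-main}

In view of \eqref{weight} and Proposition~\ref{lower}, Theorem~\ref{main} follows
from a more precise statement.

\begin{theorem}\label{precise}
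We have $u\le2\tau$ and
$$
C(\A)=O\Bigl(u\,\log^2(2u)\,\log\sum_{V\in\A}2^{\codim V}\Bigr).
$$
\end{theorem}

The tree will work in rounds, each of which looks only in the directions normal to
one essential subspace. The first lemma shows that these directions bear on every
member of $\A$. It is a homological counterpart of the observation of Nisan and
Smolensky that each certificate of a Boolean function meets each monomial of top
degree (see \cite{BdW}). Part (1) is close to the comparison of lcm-lattices in
\cite{GPW}.

\begin{lemma}\label{hit}
Let $W$ be an affine subspace lying in no member of $\A$.
\begin{enumerate}
\item $u(W)\le u$.
\item Let $X$ be essential in $W$, of codimension $u(W)$, and let $V\in\A$ meet
$W$. Then some nonconstant affine function on $W$ vanishes on $V\cap W$ and is
constant on $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given affine subspaces $\emptyset\ne Z\subseteq W'\subseteq W$, filter $T_{W'}(Z)$
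by the codimension of $W_J$ in $W$. Removing an element of $J$ either preserves
$W_J$ or lowers its codimension. So the $j$th quotient of the filtration is
\begin{equation}\label{filtration}
\bigoplus_{Y\cap W'=Z,\ \codim_WY=j}T_W(Y).
\end{equation}
Every $Y$ occurring here has $\codim_WY\ge\codim_{W'}Z$. If $Z$ is essential in
$W'$, then one of these $Y$ is essential in $W$. Applied to the pair
$W\subseteq\R^n$, this proves (1).

Suppose that (2) fails, and put $W'=V\cap W$. The normal spaces of $X$ and $W'$ in
$W$ meet only in $0$, so $Z=X\cap W'$ is nonempty and has codimension $u(W)$ in
$W'$. The quotient \eqref{filtration} is zero for $j<u(W)$. It is acyclic for
$j>u(W)$, by the definition of $u(W)$. For $j=u(W)$ it has $T_W(X)$ as a direct
summand. Hence $T_{W'}(Z)$ has nonzero homology. But $W'\subseteq V$, so $W'_J$
does not depend on whether $V\in J$. Adjoining $V$ to $J$ is therefore a
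contracting homotopy of $T_{W'}(Z)$, a contradiction.
\end{proof}

The next example shows that homology cannot be replaced by the M\"obius function
$\mu$ in Lemma~\ref{hit}(2).

\begin{example}
In $\R^3$, take the three coordinate planes and the line $X$ given by
$x_1=x_2=x_3$. The open interval below the origin is the disjoint union of a
circle and a point. So the origin is essential, but its M\"obius value is $0$.
Thus $X$ has the largest codimension among the elements with nonzero M\"obius
value, and yet it is transversal to each plane.
\end{example}

\begin{lemma}\label{codim}
$u\le2\tau$.
\end{lemma}

\begin{proof}
Let $X>\hat0$ and $H_p(T(X))\ne0$. Theorem~\ref{GM} gives $\codim X-p\le\tau$, so
it remains to show $p\le\tau$. Take a variable $z_Y$ for each $Y\in[\hat0,X]$, and
put $m_Z=\prod_{Y\not\ge Z}z_Y$ for $Z\in[\hat0,X]$. The map $Z\mapsto m_Z$ is
injective and sends joins to least common multiples. So the monomials of the atoms
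generate an ideal $I$ with lcm-lattice $[\hat0,X]$. By Theorems~\ref{monomial} and
\ref{GM},
\[
2^p\le\sum_j\beta_j(R/I)=\sum_{Y\le X}\sum_j\dim H_j(T(Y))\le2^\tau.\qedhere
\]
\end{proof}

\subsection{Finding half of the signs}

Each round needs a weighted form of point location, with a deterministic tree of
nearly linear depth. For randomized trees, bounds of this quality are due to
\cite{HKLM}. The proof below uses double sampling, as does \cite{KLM}, and the
halving principle of Fredman \cite{Fr}.

\begin{proposition}\label{half}
Let finitely many affine functions on $\R^d$ carry nonnegative weights. There is a
tree of depth $O(d\log^22d)$ such that, at each leaf, the functions whose signs
are known carry at least half of the weight. In particular, the signs of $N$ affine
functions can all be found with $O(d\log^2(2d)\log 2N)$ tests.
\end{proposition}

After homogenizing, we may assume that the functions are linear forms, that
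$d\ge2$, and that the total weight is $1$. All our tests will be linear forms, so
the cells are cones. We say that a set $S$ of forms \emph{controls} $h$ at $x$ if
\begin{equation}\label{control}
h=\sum_{a\in S}\gamma_a a\qquad\text{with}\qquad
\sum_{a\in S}|\gamma_a a(x)|\le d\,|h(x)|
\end{equation}
for some real numbers $\gamma_a$.

\begin{lemma}\label{sample}
There is a set $S$ of at most $s=O(d\log d)$ forms which, at every point $x$,
controls forms of total weight at least $3/4$.
\end{lemma}

\begin{proof}
First, for any finite set $S$ and any $x$, some linearly independent
$B\subseteq S$ controls all of $S$ at $x$. To see this, choose a basis $B_0$ among
the members that vanish at $x$. Extend it to a basis $B$ of $S$ so that the forms
$b/b(x)$, $b\in B-B_0$, have the largest possible absolute determinant modulo the
span of $B_0$. By Cramer's rule, if $h\in S$ and $h(x)\ne0$, then the coefficients
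of these forms in $h/h(x)$ are at most $1$ in absolute value. If $h(x)=0$, then
$h$ is in the span of $B_0$.

Now draw two independent sequences $S,S'$ of $s\ge32$ forms according to the
weights. Suppose that $S$ does not have the asserted property. Then, at some $x$,
an independent $B\subseteq S$ controls all of $S$ but fails to control forms of
weight more than $1/4$. By Chebyshev's inequality, with probability at least $1/2$
it fails on at least $s/8$ terms of $S'$.

Fix the $2s$ forms, and exchange the $i$th terms of $S$ and $S'$ with probability
$1/2$, independently for each $i$. There are at most $(2s+1)^d$ independent sets
$B$ among these forms. Once $B$ and the signs of the $2s$ forms at $x$ are fixed,
each condition \eqref{control} is a linear inequality in $x$, or is impossible. So
at most $(4s+1)^{3d}$ sets of positions occur as the set on which some $B$ fails at
some $x$. A given set of at least $s/8$ positions lands entirely in $S'$ with
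probability at most $2^{-s/8}$. Hence $S$ fails with probability at most
$2(4s+1)^{3d}2^{-s/8}$, which is less than $1$ for a suitable $s=O(d\log d)$.
\end{proof}

\begin{lemma}\label{ratio}
Let $B$ be a set of at most $d$ forms that are known to be positive. Suppose we are
given at most $N$ triples $(b,b',\theta)$, with $b,b'\in B$, $\theta>0$ and
$N\ge2$. With $O(d\log^2N)$ tests we can make known, for each triple, one of the
inequalities $b/b'\le N\theta$ and $b/b'\ge\theta/N$.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the set of sign vectors of the forms $b-\theta b'$ on the
current cell. For each triple not yet settled, choose one of the inequalities
$b/\theta\le b'$ and $\theta b'\le b$ that holds for at least half of
$\mathcal V$. A fraction at least $1/d$ of the chosen inequalities share their right
side $c\in B$. Write these as $g_1\le c,\dots,g_k\le c$, and test whether the
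average of the $g_i$ is at most $c$.

If it is, then $g_i\le Nc$ for every $i$, since all the $g_i$ are positive. This
settles the $k$ triples, so it happens $O(d\log N)$ times. If it is not, bisect the
list repeatedly, keeping a half whose average exceeds $c$. After $O(\log N)$ tests
we know that some $g_i>c$, which at least halves $\mathcal V$. This happens at most
$d\log(2N+1)$ times.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{half}]
Take $S$ and $s$ from Lemma~\ref{sample}, and put
$$
\Lambda=s^s,\qquad \eta=\frac1{10d^2\Lambda},\qquad \varepsilon=\frac1{8d}.
$$
Each of Steps 1--4 uses $O(d\log^2d)$ tests.

\medskip
\emph{Step 1. Signs.}
Test every member of $S$. Let $E$ be the common kernel of those that vanish, and
regard all forms from now on as forms on $E$. Let $P$ be the family of the other
members, multiplied by $\pm1$ so as to be positive.

\medskip
\emph{Step 2. A basis.}
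Start with $B=P$. While there is a nontrivial relation $\sum_{b\in B}c_bb=0$,
bisect its support repeatedly, keeping a half on which the average of $|c_b|b$ is
largest. This finds $b_0$ for which $\sum_b|c_b|b\le s|c_{b_0}|b_0$ is known.
Delete $b_0$ from $B$. In the end $B$ is a basis of the span of $P$.

For $g=\sum_{b\in B}c_b(g)b$, call the forms $t_b(g)=|c_b(g)|b$ the \emph{terms}
of $g$. Eliminating one deleted form from an expansion multiplies the sum of the
terms by at most $s$. So it is known that
\begin{equation}\label{terms}
\sum_{b\in B}t_b(a)\le\Lambda a\qquad(a\in P).
\end{equation}

\medskip
\emph{Step 3. Rough ratios.}
Consider a pair $\{b,b'\}\subseteq B$, taken in a fixed order. If $c_b(g)$ and
$c_{b'}(g)$ are nonzero, put $\rho(g)=|c_{b'}(g)/c_b(g)|$, so that
$t_b(g)/t_{b'}(g)=(b/b')/\rho(g)$. Choose a set $\Theta$ of at most $s+2d^2$
positive numbers with two properties. It contains every $\rho(a)$, $a\in P$, that
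is defined. For each component of $(0,\infty)-\Theta$, the given forms $h$ with
$\rho(h)$ in that component have weight at most $1/(2d^2)$.

Put $N=d^2(s+2d^2)$ and $\Gamma=N/\eta$. Apply Lemma~\ref{ratio} to the triples
$(b,b',\theta\Gamma)$ and $(b,b',\theta/\Gamma)$, for all pairs and all $\theta$ in
the corresponding set $\Theta$. Let $K$ be the resulting cell. For each $\theta$,
one of
$$
b/b'\ge\theta/\eta,\qquad b/b'\le\eta\theta,\qquad
\theta/(N\Gamma)\le b/b'\le N\Gamma\theta
$$
holds throughout $K$. If the third holds for some $\theta$, we \emph{link} $b$ and
$b'$.

Call a form $g$ in the span of $B$ \emph{separated} if, for each unlinked pair, one
of $t_b(g)$ and $t_{b'}(g)$ is at most $\eta$ times the other throughout $K$. For a
given unlinked pair this can fail only if $\rho(g)$ lies in the component of
$(0,\infty)-\Theta$ that contains the values of $b/b'$. Hence all members of $P$
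are separated, and the given forms in the span of $B$ that are not separated have
weight at most $\binom d2/(2d^2)\le1/4$.

Fix a point of $K$. For a nonzero separated form $g$, let $b_g\in B$ index a largest
term of $g$ at this point. Then, throughout $K$,
\begin{equation}\label{small}
t_b(g)\le\eta\,t_{b_g}(g)\qquad\text{if $b\ne b_g$ is not linked to $b_g$},
\end{equation}
and $t_b(g)\le(N\Gamma)^2t_{b_g}(g)$ for every $b$. With \eqref{terms}, this gives
$$
t_{b_a}(a)/\Lambda\le a\le d(N\Gamma)^2t_{b_a}(a)\qquad(a\in P).
$$
Link each $a\in P-B$ to $b_a$ as well. For every link, the logarithm of the ratio
of its two ends now lies in a known interval of length $d^{O(1)}$.

\medskip
\emph{Step 4. Fine ratios.}
Call the connected components of the graph of links \emph{clusters}, and choose a
spanning tree in each. For each edge of these trees, use $O(\log d)$ tests to
confine the natural logarithm of the ratio to an interval of length
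$\varepsilon/s$. On the final cell, the ratio of any two members of a cluster
varies by a factor of at most $e^\varepsilon$.

\medskip
\emph{Step 5. Half of the signs are known.}
Let $x$ be a point of the final cell, and let $S$ control $h$ at $x$. If $h(x)=0$,
then \eqref{control} shows that $h$ vanishes on $E$. Otherwise $h$ is a nonzero
form in the span of $B$. Since $3/4-1/4=1/2$, it suffices to show that if $h$ is
separated, then $h(x')$ has the sign of $h(x)$ for every $x'$ in the final cell.

Let $D$ be the cluster of $b_h$. Rescale $x'$ so that $b_h(x')=b_h(x)$. Then
$|a(x')-a(x)|\le2\varepsilon a(x)$ for $a\in D$. Choose $y\in E$ with $b(y)=b(x')$
for $b\in B\cap D$ and $b(y)=b(x)$ for $b\in B-D$. By \eqref{small} and
\eqref{terms}, $t_b(a)\le\eta\Lambda a$ on $K$ whenever $a\in P$ and $b\in B$ lie in
different clusters. Therefore
\begin{align*}
|a(y)-a(x)|&\le d\eta\Lambda\,a(x)&&(a\in P-D),\\
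|a(y)-a(x')|&\le d\eta\Lambda\,(a(x)+a(x'))\le3d\eta\Lambda\,a(x)&&(a\in D).
\end{align*}
In both cases
$|a(y)-a(x)|\le(2\varepsilon+3d\eta\Lambda)a(x)=\frac{11}{20d}a(x)$. By
\eqref{control},
$$
|h(y)-h(x)|\le\tfrac{11}{20}|h(x)|.
$$
The term $t_{b_h}(h)$ has the same value at $x$ and $x'$, and this value is at most
$d\Lambda|h(x)|$ by \eqref{control} and \eqref{terms}. So \eqref{small} gives
$$
|h(x')-h(y)|\le2d\eta\cdot d\Lambda|h(x)|=\tfrac15|h(x)|.
$$
Thus $|h(x')-h(x)|\le\frac34|h(x)|$, and the signs agree. The last assertion of the
proposition follows by repeating the construction with equal weights on the
functions whose signs are still unknown.
\end{proof}

\subsection{Constructing the tree}

\begin{proof}[Proof of Theorem~\ref{precise}]
The first assertion is Lemma~\ref{codim}. For the second, we maintain an affine
subspace $W$ known to contain $x$, and a list of members of $\A$ such that the
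unlisted members are known not to contain $x$. Initially $W=\R^n$ and all members
are listed.

At the start of a round, delete from the list all members that miss $W$. If a
member of $\A$ contains $W$, then $x\notin\M_\A$. If the list is empty, then
$x\in\M_\A$. Otherwise give each listed $V$ the weight $2^{\codim_W(V\cap W)}$.
Choose $X$ essential in $W$ of codimension $u(W)$. Here essential refers to the
whole of $\A$, including the unlisted members.

For each listed $V$, Lemma~\ref{hit} gives a nonconstant affine function $f_V$ on
$W$ that vanishes on $V\cap W$ and is constant on $X$. All the $f_V$ factor through
the quotient of $W$ by the directions of $X$, an affine space of dimension
$u(W)\le u$. By Proposition~\ref{half}, $O(u\log^22u)$ tests determine the sign of
$f_V(x)$ for members carrying at least half of the weight. If the sign is nonzero,
delete $V$. If it is zero, add the equation $f_V=0$ to $W$.

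In the latter case either $V$ misses the new $W$ or its weight is at least halved.
No weight increases when $W$ shrinks. So each round multiplies the total weight by
at most $3/4$. The total starts at $\sum_V2^{\codim V}$ and is at least $2$ as long
as the process continues, which bounds the number of rounds as required.
\end{proof}

\section{The exponent two is best possible}\label{sec-sharp}

We first need a small set of points that meets every large convex subset of the
cube.

\begin{lemma}\label{net}
Let $r\ge3$. For a suitable $m_0=2^{O(r)}$, with probability at least $1/2$, a set
of $m_0$ independent uniform points of $[0,1]^r$ meets every compact convex subset
of volume at least $2^{-r}$.
\end{lemma}

\begin{proof}
Let $K$ be such a subset. Since
$\int_K\vol(K\cap(2g-K))\,dg=2^{-r}\vol(K)^2$, it contains a centrally symmetric
convex body $K'$ of volume at least $4^{-r}$. In the norm defined by $K'$, a maximal
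$\frac12$-separated subset of $K'$ has at most $5^r$ points. Comparing support
functions shows that its convex hull contains $K'$ shrunk by the factor $\frac12$.
So $K$ contains a polytope with at most $5^r$ vertices and volume at least $8^{-r}$.

Polytopes in $\R^r$ with at most $k$ vertices have VC-dimension at most
$8r^2k\log k$ \cite{Ku}. For a class of VC-dimension $v$, a sample of size
$O(v\epsilon^{-1}\log\epsilon^{-1})$ meets all members of measure at least
$\epsilon$ with probability at least $1/2$ \cite{HW}. Take $k=5^r$ and
$\epsilon=8^{-r}$.
\end{proof}

We place the coordinates on the edges of a complete graph. This layout, and the use
of a Shearer-type inequality with it, come from the sink function of Chattopadhyay,
Mande and Sherif \cite{CMS}.

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $n=r(r+1)/2$, and index the coordinates of $\R^n$ by the edges of the complete
graph on $\{0,\dots,r\}$. Let $\pi_i:\R^n\to\R^r$ record the coordinates of the
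edges at $i$. Choose $P_0,\dots,P_r$ independently as in Lemma~\ref{net}. With
positive probability they all have the stated property and all coordinates of all
their points are distinct. Put
$$
\A=\{\pi_i^{-1}(p): 0\le i\le r,\ p\in P_i\},\qquad m=(r+1)m_0.
$$
Two members with the same $i$ are parallel. Members with different indices $i,j$
prescribe different values on the edge $ij$. So the members are pairwise disjoint.

A tree of depth $D$ for $\A$ has at most $2^D$ leaves with $n$-dimensional cells.
These cells lie in $\M_\A$ and cover $(0,1)^n$ up to a null set. Let $K$ be the
intersection of one of them with $(0,1)^n$. The open convex set $\pi_i(K)$ misses
$P_i$, so its volume is at most $2^{-r}$. Each coordinate is recorded by exactly two
of the $\pi_i$, so the uniform cover inequality \cite{BT} gives
$$
\vol(K)^2\le\prod_{i=0}^r\vol(\pi_i(K))\le2^{-r(r+1)}.
$$
Hence $D\ge r(r+1)/2$.

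Let $\A'$ consist of the subspaces $\{x_1=j,\ x_2=\dots=x_r=0\}$ of $\R^n$, for
$j=1,\dots,m$. Binary search gives $C(\A')=O(r+\log m)=O(r)$. Both complements are
simply connected, since $r\ge3$. By Theorem~\ref{GM}, their reduced integral
cohomology is $\mathbb Z^m$, concentrated in degree $r-1$. The Hurewicz and
Whitehead theorems now give the homotopy type.
\end{proof}

The same gap occurs for linear subspaces. Place $\R^n$ at height $x_0=1$ in
$\R^{n+1}$, replace each member by its linear span, and add the hyperplane $x_0=0$.
The complement becomes $\M_\A\times(\R-\{0\})$, and $C$ changes by at most $1$.

\section{Arbitrary semilinear sets}\label{sec-general}

If a function on an affine space is a polynomial in step functions, its
\emph{degree} is the least degree of such an expression, with all affine functions
allowed. Constants have degree $0$. The \emph{germ} of $F$ at $p$ is
$F_p(v)=\lim_{t\downarrow0}F(p+tv)$. The germ of $[\ell>0]$ is constant if
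$\ell(p)\ne0$, and otherwise it is the step function of the linear part of $\ell$.
So neither restriction nor passage to a germ raises the degree.

We start with a form of the relations of Varchenko and Gelfand \cite{VG}.

\begin{lemma}\label{dependent}
If $\ell_1,\dots,\ell_k$ have linearly dependent linear parts, then
$\prod_i[\ell_i>0]$ has degree less than $k$.
\end{lemma}

\begin{proof}
There is an identity $\sum_{i\in I}c_i\ell_i-\sum_{j\in J}c_j\ell_j=c$, where $I$
and $J$ are disjoint and not both empty, and all $c_i,c_j>0$. After negating it if
necessary, $c\le0$, and $I\ne\emptyset$ if $c=0$. Then
$\prod_{i\in I}[\ell_i>0]\prod_{j\in J}(1-[\ell_j>0])=0$. Expanding this expresses
the product over $I\cup J$ by shorter products.
\end{proof}

In the next two lemmas, $F$ is a polynomial of degree at most $\delta$ in the step
functions of a family $\HH$ of $N$ affine functions, and $e=\deg F\ge1$. Take an
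expression for $F$ of degree $e$, apply Lemma~\ref{dependent}, and group the
remaining products of length $e$ by the common zero set of their affine functions.
This gives
$$
F=\sum_\Phi F^\Phi+(\text{terms of degree less than }e),
$$
where the $\Phi$ are distinct affine subspaces of codimension $e$, and $F^\Phi$ is a
combination of products of $e$ step functions whose affine functions cut out $\Phi$.
We may assume that each $F^\Phi$ has degree exactly $e$, and we call these $\Phi$ the
\emph{leading flats}.

A point $p$ of an affine subspace $\Psi$ is \emph{generic} if every member of $\HH$
that vanishes at $p$ vanishes on $\Psi$. At such a point,
\begin{equation}\label{germ}
F_p(v)=\sum_{\Phi\supseteq\Psi}F^\Phi(p+v)+(\text{terms of degree less than }e).
\end{equation}
Indeed, $F_p$ depends only on the signs of $\HH$ at $p$. So we may move $p$ slightly
within $\Psi$ until it lies on no leading flat that does not contain $\Psi$.

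\begin{lemma}\label{leading}
Let $p$ be a generic point of a subspace $\Psi$ of codimension $k\ge e$. Then
$\deg F_p=k$ if and only if $\Psi$ is a leading flat. Every leading flat is cut out
by $e$ members of $\HH$.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{germ}. The germ $F_p$ involves only members
of $\HH$ that vanish on $\Psi$. If their span has dimension less than $e$, then
$\deg F_p<e$ by Lemma~\ref{dependent}. This proves the second assertion.
\end{proof}

The next lemma takes the place of Lemmas~\ref{hit} and \ref{codim}. It uses the
following theorem from \cite{NS}: if $g:\{0,1\}^k\to\{0,1\}$ changes its value at
the origin whenever a single bit is flipped, then $k\le2(\deg g)^2$, where $\deg g$
is the degree of $g$ as a real multilinear polynomial. The use of supports was
suggested by the Sylvester--Gallai arguments of Saxena and Seshadhri \cite{SS}.

\begin{lemma}\label{independent}
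Suppose that $F$ takes only the values $0$ and $1$, and put $w=2+\log N$. If
$\Phi_1,\dots,\Phi_K$ are leading flats whose normal spaces $U_1,\dots,U_K$ form a
direct sum, then $K\le4(\delta w)^4$.
\end{lemma}

\begin{proof}
The $\Phi_i$ have a common point, which we take as the origin. The \emph{support}
of a form in $\bigoplus U_i$ is the set of indices of its nonzero components. The
support of a flat containing $\bigcap\Phi_i$ is the union of the supports of the
forms in its normal space.

Choose $I\subseteq\{1,\dots,K\}$ uniformly at random. With probability at least
$1/2$ we have $|I|\ge K/2$. With probability at most $N2^{-w}=1/4$, some member of
$\HH\cap\bigoplus U_i$ has a support of size more than $w$ inside $I$. So we can fix
$I$ with $|I|\ge K/2$ such that every member of $\HH$ vanishing on
$\Phi_I=\bigcap_{i\in I}\Phi_i$ has support of size at most $w$. By
Lemma~\ref{leading}, every leading flat containing $\Phi_I$ has support of size at
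most $\delta w$.

Partition $I$ into supports of such leading flats, choosing each time a largest
support within the unused part of $I$. This is possible because $\Phi_i$ has support
$\{i\}$. Some size $s$ occurs
$$
k\ge K/(2\delta^2w^2)
$$
times. Let $\Psi_1,\dots,\Psi_k$ be the corresponding flats, let $N_1,\dots,N_k$ be
their normal spaces, and put $\Psi=\bigcap\Psi_j$. The $N_j$ have disjoint supports.
The support of any leading flat $\Phi\supseteq\Psi$ was still unused when the first
$\Psi_j$ was chosen, so it has size at most $s$.

Let $G$ be the germ of $F$ at a generic point of $\Psi$. For each $j$, choose an
$e$-dimensional linear subspace $E_j$ that is complementary to $\Psi_j$ and lies in
all the other $\Psi_i$. We claim that $G$ is not constant on $E_j$. Suppose that the
normal space $U$ of a leading flat $\Phi\supseteq\Psi$ restricts injectively to
$E_j$. Then $U\subseteq\bigoplus N_i$ projects onto $N_j$. So the support of $\Phi$
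contains that of $\Psi_j$, and hence equals it. It follows that $U=N_j$ and
$\Phi=\Psi_j$. By Lemma~\ref{dependent}, every summand of \eqref{germ} other than
$F^{\Psi_j}$ therefore has degree less than $e$ on $E_j$. The restriction of
$F^{\Psi_j}$ has degree $e$, since $F^{\Psi_j}$ is its pullback under the projection
along $\Psi_j$. This proves the claim.

Choose $v_j\in E_j$ with $G(v_j)\ne G(0)$, and define
$g(\xi)=G(\sum_j\xi_jv_j)$ for $\xi\in\{0,1\}^k$. The germ $G$ is a polynomial of
degree at most $\delta$ in the step functions of members of $\HH$ that vanish on
$\Psi$. Each such member has nonzero components in at most $w$ of the $N_j$, so its
value depends on at most $w$ bits of $\xi$. Hence $\deg g\le\delta w$, and
$k\le2\delta^2w^2$ by \cite{NS}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
A tree of depth $D$ has fewer than $3^D/2$ tests. Sum the indicator functions of its
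accepting cells, using $[\ell=0]=1-[\ell>0]-[-\ell>0]$. This gives
$\lambda\le D+\log3^D\le3D$.

Conversely, write the indicator function of $\Sigma$ as a polynomial of degree at
most $\delta$ in the step functions of $\HH$, where $|\HH|=N$ and
$\delta+\log N=\lambda$. We maintain a space $Q$ of linear forms, initially $0$. Let
$E$ be the set of points at which all forms of $Q$ have the same values as at $x$.
Let $F$ be the restriction of the indicator function to $E$, and put $e=\deg F$. The
tree knows the direction of $E$ but not its position. Each round has two steps.

\medskip
\emph{Step 1. Finding the leading flats.}
Consider a set $J$ of at most $\delta$ members of $\HH$ whose linear parts are
independent modulo $Q$, and let $\Psi_J$ be its zero set in $E$. If $\ell\in\HH$ is
constant on $\Psi_J$, then $\ell$ is a combination of the members of $J$ plus an
affine function $g_{J,\ell}$ with linear part in $Q$, and its value on $\Psi_J$ is
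$g_{J,\ell}(x)$. There are at most $(N+1)^{\delta+1}$ functions $g_{J,\ell}$. Find
all their signs by Proposition~\ref{half}, applied in dimension $\dim Q$.

Choose a direction in $\Psi_J$ along which every other member of $\HH$ is
nonconstant. Points of $\Psi_J$ far out in this direction are generic, and the signs
of all members of $\HH$ there are now known. So the germ of $F$ at these points is
known. By Lemma~\ref{leading}, $e$ is the largest $|J|$ for which this germ has
degree $|J|$. If $e=0$, the germ for $J=\emptyset$ gives the constant value of $F$,
and we stop. Otherwise the sets $J$ attaining the maximum give the normal spaces of
all leading flats.

\medskip
\emph{Step 2. Lowering the degree.}
Choose a maximal family of these normal spaces whose sum is direct, and enlarge $Q$
by lifts of them. By Lemma~\ref{independent}, $\dim Q$ grows by at most
$4\delta^5w^4$. The normal space of every leading flat meets the chosen sum
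nontrivially. So, by Lemma~\ref{dependent}, every $F^\Phi$ has degree less than $e$
on the new $E$.

\medskip
There are thus at most $\delta+1$ rounds, and
$\dim Q\le4\delta^6w^4=O(\lambda^{10})$ throughout. A round uses
$O(\lambda^{10}\log^2(2\lambda)\,\lambda^2)$ tests, so the total is
$O(\lambda^{14})$.
\end{proof}

It follows that the M\"obius function, the invariant used in \cite{BLY}, also
determines the complexity of an arrangement up to a polynomial.

\begin{corollary}
Let $\rho$ be the largest codimension of an $X\in L_\A$ with $\mu(\hat0,X)\ne0$, and
put $t=\rho+\log|\A|$. Then $t/6\le C(\A)\le O(t^{14})$.
\end{corollary}

\begin{proof}
The number $\mu(\hat0,X)$ is the Euler characteristic of $T(X)$, so
$\rho\le u\le2\tau$. Also $\log|\A|\le\tau$ by \eqref{weight}. This gives the lower
bound. For the upper bound, choose $\codim V\le\rho$ equations for each member $V$.
Every $X\in L_\A$ is cut out by $\codim X$ of them. The indicator function of
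$\M_\A$ is $\sum_X\mu(\hat0,X)\mathbf 1_X$, so
$\lambda(\M_\A)\le\rho+\log(2\rho|\A|)=O(t)$.
\end{proof}

\section{Examples from shellable complexes and matroids}\label{sec-examples}

For a diagonal arrangement, the tree of Theorem~\ref{precise} can be built from
\emph{comparisons}, that is, tests of the functions $x_i-x_j$. So arbitrary linear
tests save at most a square, up to a logarithmic factor.

\begin{corollary}\label{diagonal}
Membership in a diagonal arrangement can be decided with $O(\tau^2\log2\tau)$
comparisons.
\end{corollary}

\begin{proof}
Follow the proof of Theorem~\ref{precise}, with $W$ given by a partition of the
coordinates into blocks known to be equal. The subspace $X$ arises from $W$ by
mergers that involve at most $2u$ blocks. Sort the values of these blocks with
$O(u\log2u)$ comparisons, and merge the equal ones. Regarded as a form in the values
of the blocks, $f_V$ is nonzero and has coefficient sum $0$. It involves only sorted
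blocks that meet the index set of $V$, so there are at least two such blocks. Thus
every listed $V$ is either deleted or drops in codimension. There are at most
$\max_V\codim V\le u\le2\tau$ rounds.
\end{proof}

Let $\Delta$ be a simplicial complex on $[n]=\{1,\dots,n\}$ with
$\dim\Delta\le n-3$. The arrangement $\A_\Delta$ has one member for each facet $F$,
on which the coordinates outside $F$ are equal. Suppose that $F_1,F_2,\dots$ is a
shelling. Let $G_i$ be obtained from $F_i$ by removing every $v$ such that
$F_i-\{v\}$ lies in an earlier facet. An \emph{ordered shelling-trapped
decomposition} is a sequence $D$ of $p\ge1$ pairs $(\bar\sigma_j,F_{i_j})$, where the
sets $\bar\sigma_j\subseteq[n]$ are pairwise disjoint and
$G_{i_j}\subseteq[n]-\bar\sigma_j\subseteq F_{i_j}$. Put
$\deg D=\sum_j(n-|F_{i_j}|-2)$.

By Kim's theorem \cite[Theorem 5.4]{Kim} and Alexander duality,
$\dim\widetilde H^i(\M_{\A_\Delta})$ is the number of such $D$ of degree $i$. Hence
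\begin{equation}\label{kim}
\tau(\A_\Delta)=\log\Bigl(1+\sum_D2^{\deg D}\Bigr).
\end{equation}
By Proposition~\ref{lower} and Corollary~\ref{diagonal}, the shelling therefore
bounds $C(\A_\Delta)$ from both sides. For matroids the lower bound has the right
order.

\begin{proposition}
Let $M$ be a loopless matroid of rank $k\ge2$ on $[n]$, and let $q$ be the largest
number of pairwise disjoint bases. Deciding whether $x$ is constant on some basis
has complexity $\Theta(n\log2q)=\Theta(\tau)$.
\end{proposition}

\begin{proof}
The arrangement is $\A_\Delta$, where $\Delta$ is the independence complex of the
dual matroid. This complex is shellable \cite{Bj92}. Let $\bar\sigma$ be a spanning
set of $M$, and let $F_i$ be the last facet containing $\sigma=[n]-\bar\sigma$. Each
$v\in F_i-\sigma$ can be exchanged into the basis $[n]-F_i$. This gives another
facet, which contains $F_i-\{v\}\supseteq\sigma$ and so is earlier. Thus
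$G_i\subseteq\sigma$, and every sequence of disjoint spanning sets contributes to
\eqref{kim}.

The supersets of one basis give $\tau\ge n-2$. If $q\ge2$, fix
$p=\lfloor q/2\rfloor$ disjoint bases, and add each of the at least $n/2$ other
elements to one of them or to none. This gives $\tau\ge\frac n2\log(p+1)$. Since
$\tau\ge1$, in all cases $\tau=\Omega(n\log2q)$.

For the upper bound, maintain disjoint spanning sets, starting from $[n]$, such that
any basis on which $x$ is constant lies in one of them. In each round, split every
set at its median value, using a number of comparisons linear in its size
\cite{BFPRT}. Accept if the elements equal to the median span $M$. Otherwise keep
those of the lower and upper parts that span, and reject when no set remains. After
$j$ rounds there are at most $q$ sets, each of size at most $n/2^j$. The total cost is
$O(\sum_j\min(n,qn/2^j))=O(n\log2q)$.
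\end{proof}

For uniform matroids this is the $k$-equal theorem of \cite{BLY,BL}. The arrangements
of Theorem~\ref{sharp} are not diagonal, and we do not know whether the exponent $2$
is needed in Corollary~\ref{diagonal}. Nor do we know whether the logarithmic factor
in Theorem~\ref{main} can be removed.

\end{document}
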